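\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,algorithm,algpseudocode}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\grad}{\nabla}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\kvar}{\kappa_{\textnormal{var}}}
\DeclareMathOperator{\tr}{tr}

\title{Derivative-Free Optimization with Limited Memory:\\ Lower Bounds and the Cost of Scalability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Scalable methods for derivative-free optimization (DFO), such as random subspace methods, avoid storing a full quadratic model. We prove that this has an unavoidable cost in objective evaluations. For nonconvex objectives in $n$ variables with Lipschitz gradient and Hessian, and $\epsilon$ polynomially small in $n$, every randomized algorithm that keeps $S$ bits between evaluations needs $\Omega(\min\{n\epsilon^{-7/4},\,n^2S^{-1/2}\epsilon^{-3/2}\})$ exact evaluations to find an $\epsilon$-critical point. The first term is attained, up to a logarithm, with near-linear memory and even for second-order critical points. A method that stores a full Hessian is faster by a polynomial factor. The same separation holds for methods that use gradients.
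\end{abstract}

\section{Introduction}

This paper concerns the minimization of a smooth nonconvex function of many variables from its values alone, the large-scale regime of derivative-free optimization (DFO) \cite{Conn,Larson}. Full-space model-based methods keep a quadratic model with order $n^2$ coefficients, which becomes impractical as the dimension $n$ grows. Random subspace methods \cite{CR23,Chaudhry} remove this burden, and Cartis and Roberts \cite{CR24} extended them to quadratic models and second-order critical points. They set two aims for a practical method: linear algebra whose cost grows only linearly with $n$, and economical use of evaluations, with full-space solvers as the benchmark. A basic question lies behind these aims. Can a method that stores little be as economical as one that stores a full model?

The best known upper bounds suggest a gap. When the gradient and Hessian are Lipschitz, accelerated methods keep a few vectors and use $\tilde O(\epsilon^{-7/4})$ gradients \cite{Agarwal,Carmon18}, or $\tilde O(n\epsilon^{-7/4})$ values \cite{ZhangGu}. Storing a Hessian and reusing it \cite{Doikov23} gives $O(n^{3/2}\epsilon^{-3/2})$ values for small $\epsilon$ \cite{DG}. Adil et al.\ \cite{Adil} combined the two ideas and obtained $\tilde O(n+n^{1/3}\epsilon^{-3/2})$ gradients, which corresponds to $\tilde O(n^2+n^{4/3}\epsilon^{-3/2})$ values. A quasi-Newton method attains the same exponents \cite{Mokhtari}.

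Existing lower bounds for this problem cannot decide whether the storage is needed. The gradient bounds of \cite{Carmon20,Zhou,ZSS} and the exact-value bounds of \cite{Xia,Peng} hold with unlimited memory, so they apply equally to both kinds of method. Lower bounds that do depend on memory were asked for in \cite{Woodworth} and are known for nonsmooth convex minimization \cite{Marsden,Blanchard,ChenPeng}. There, a nonsmooth barrier reveals one row of a hidden matrix per query. A small Hessian Lipschitz constant forces any steep barrier to be almost quadratic, and an exact value of a quadratic involves all of its coefficients at once.

\subsection{Contributions}
We show that the answer to the question is negative. Here we suppress the Lipschitz constants and the initial objective gap, and take $n^{-O(1)}\leq\epsilon\leq n^{-2/3}$ and $n\leq S\ll n^2$.
\begin{itemize}
\item Every randomized algorithm with $S$ bits of memory needs
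\[
\Omega\left(\min\left\{n\epsilon^{-7/4},\ n^2S^{-1/2}\epsilon^{-3/2}\right\}\right)
\]
exact evaluations to find a point with $\|\grad f(x)\|\leq\epsilon$ (Theorem~\ref{thm_lower}). Nothing is assumed about its models, its subspaces or its running time. With gradient evaluations, the same bound holds divided by $n$.
\item This determines the complexity of DFO with near-linear memory. For $\epsilon\geq n^{-2}$ it is $\tilde\Theta(n\epsilon^{-7/4})$, for first- and second-order critical points alike. At $\epsilon=n^{-2}$ it exceeds the full-space bound by a factor $\tilde\Omega(n^{1/6})$, and attaining that bound requires $\tilde\Omega(n^{4/3})$ bits. If the Hessian varies by only $O(\sqrt\epsilon)$, then the factor is $\tilde\Omega(\sqrt n)$, and $\tilde\Omega(n^2)$ bits are required to remove it.
\end{itemize}
To our knowledge, these are the first lower bounds showing that the speedup from stored curvature in smooth nonconvex optimization needs superlinear memory.

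The main new tool is an inequality for adaptive exact linear measurements of a log-concave random vector (Lemma~\ref{lem_dilation}). We apply it to a Wishart matrix, the ensemble used by Braverman et al.\ \cite{Braverman} for matrix--vector products. Their argument rests on the unexplored block remaining Wishart, which fails for scalar measurements. Two other ideas are borrowed. Hiding later stages of a problem behind random vectors comes from \cite{Carmon20}. Cutting a run into short windows and taking a union bound over memory states goes back to Borodin and Cook \cite{Borodin}.

\paragraph*{Structure}
Section~\ref{sec_background} defines the problem class and the memory model. Section~\ref{sec_matrix} shows that a small block of the inverse of a random Hessian is expensive to learn. Section~\ref{sec_lower} builds an objective that forces an algorithm to learn it many times, and proves the lower bound. Section~\ref{sec_upper} gives upper bounds in the same model.

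\paragraph*{Notation}
The norm $\|\cdot\|$ is Euclidean for vectors and the operator norm for matrices and higher derivatives. The coordinate vectors are $e_i$, and $E_j:=[e_1\cdots e_j]$. We write $\Pi_Y$ for the orthogonal projector onto the range of $Y$. Tildes on $O$, $\Omega$ and $\Theta$ hide powers of $\log n$. The constant $C$ may change from line to line.

\section{Background}\label{sec_background}
We minimize $f:\R^n\to\R$ from the starting point $0$.

\begin{assumption}\label{ass_f}
The objective is twice continuously differentiable, with $f\geq0$ and $f(0)\leq F$. Its gradient is $L_g$-Lipschitz and its Hessian is $L_H$-Lipschitz.
\end{assumption}

A point $x$ is \emph{$\epsilon$-critical} if $\|\grad f(x)\|\leq\epsilon$. It is \emph{second-order $\epsilon$-critical} if also $\grad^2f(x)\succeq-\sqrt{L_H\epsilon}\,I$. Our lower bound concerns the first notion, so it covers every second-order criterion that includes it, such as that of \cite{CR24}. The bounds are expressed through
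\begin{equation}
T:=\frac{F\sqrt{L_H}}{\epsilon^{3/2}},\qquad \kappa:=\frac{L_g}{\sqrt{L_H\epsilon}},\qquad
\kvar:=\sup_{x,x'}\frac{\|\grad^2f(x)-\grad^2f(x')\|}{\sqrt{L_H\epsilon}}.
\end{equation}
If $F=L_g=L_H=1$, then $T=\epsilon^{-3/2}$ and $\sqrt\kappa\,T=\epsilon^{-7/4}$. We use the memory model of \cite{Woodworth}, with free access to a random seed.

\begin{definition}\label{def_alg}
An \emph{$S$-bit algorithm with $K$ evaluations} has a random seed $\omega$, states $\sigma_t\in\{0,1\}^S$ with $\sigma_0=0$, and measurable maps $X_t,Z_t$. For $t=1,\ldots,K$ it sets
\[
x_t=X_t(\sigma_{t-1},\omega),\qquad \sigma_t=Z_t(\sigma_{t-1},f(x_t),\omega),
\]
and it returns $x_{K+1}=X_{K+1}(\sigma_K,\omega)$. With a \emph{gradient oracle}, $Z_t$ also receives $\grad f(x_t)$.
\end{definition}

Thus values are exact, queries may be placed anywhere, and computation between queries is free. Random subspaces cost no memory, since they can be read from the seed. A method that keeps $p$ vectors with $O(\log n)$-bit entries has $S=O(np\log n)$. Memory must be counted in bits, because a single unrestricted real number can encode the whole history.

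\section{Linear Measurements of a Random Hessian}\label{sec_matrix}
A \emph{linear measurement} of a symmetric $d\times d$ matrix $W$ is a number $\tr(MW)$. One value $y^TWy$ is one measurement, and one product $Wy$ consists of $d$ measurements. A \emph{procedure} is a deterministic measurable rule that chooses each $M$ from the earlier answers. We may assume that its matrices $M$ are orthonormal. If $W$ has density $\pi$, then, given the answers, $W$ has density proportional to $\pi$ on the affine subspace consistent with them. This follows by induction from Fubini's theorem, since each $M$ is fixed once the earlier answers are given.

The next lemma limits what can be learned on any such subspace. It is related to Fradelizi's comparison of the maximum of a log-concave density with its value at the mean \cite{Fradelizi}.

\begin{lemma}\label{lem_dilation}
Let $\pi$ be a log-concave density on $\R^\nu$. Let $\pi'$ be a density with mean $\Sigma$ and finite Kullback--Leibler divergence $\mathcal I$ from $\pi$. Let $X$ have density proportional to $\pi$ on an affine subspace of codimension $q$, over which $\pi$ has a positive finite integral. Then, for all $\tau\geq0$,
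\begin{equation}\label{eq_dilation}
\E\left[(1+\tau)^\nu\,\frac{\pi(X+\tau(X-\Sigma))}{\pi(X)}\right]\leq e^{\tau(2\mathcal I+3q)}.
\end{equation}
\end{lemma}
\begin{proof}
Write the subspace as $\{x:\mathcal Mx=z\}$, where $\mathcal M$ has $q$ orthonormal rows. The marginal density $p(w):=\int_{\mathcal Mx=w}\pi$ is log-concave by Pr\'ekopa's theorem \cite{Prekopa}. Put $z':=z+\tau(z-\mathcal M\Sigma)$. A change of variables, followed by log-concavity on the segment from $z'$ to $\mathcal M\Sigma$, bounds the left-hand side of \eqref{eq_dilation} by
\[
(1+\tau)^q\,\frac{p(z')}{p(z)}\leq e^{\tau q}\left(\frac{p(z)}{p(\mathcal M\Sigma)}\right)^{\tau}.
\]
Log-concavity also gives
\[
\E_{x\sim\pi}\sqrt{p(z)/p(\mathcal Mx)}=\int\sqrt{p(z)p(w)}\,dw\leq\int p\Big(\frac{z+w}2\Big)\,dw=2^q.
\]
We apply Jensen's inequality to $-\log p$, and then the Gibbs inequality $\E_{\pi'}\varphi\leq\mathcal I+\log\E_\pi e^\varphi$:
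\[
\log\frac{p(z)}{p(\mathcal M\Sigma)}\leq\E_{x\sim\pi'}\log\frac{p(z)}{p(\mathcal Mx)}\leq2\mathcal I+2q\log2.
\]
The result follows since $1+2\log2<3$.
\end{proof}

Let $\mathcal W_d(N)$ be the law of $ZZ^T$ for a standard Gaussian matrix $Z\in\R^{d\times N}$. Take integers $k,m$ with $2k\leq m\leq d/4$, and from now on let
\[
W\sim\mathcal W_d(N),\qquad N:=d+2k+1.
\]
The density $\pi(W)\propto\det(W)^ke^{-\tr W/2}$ on the positive definite cone is log-concave. We will be interested in the $m\times m$ matrix and unit vectors
\[
\Omega:=\frac{k^2}{m}E_m^TW^{-1}E_m,\qquad u_i:=\frac{\Omega e_i}{\|\Omega e_i\|}\quad(i=1,\ldots,k).
\]

\begin{lemma}\label{lem_typical}
There is an absolute constant $C_0\geq1$ such that, for $k\geq C_0$, the following hold together with probability at least $0.9$:
\begin{subequations}
\begin{align}
&\|W\|\leq9d,\qquad \tr W\leq N(d+C_0),\qquad 2k\tr W^{-1}\leq d+C_0d/k,\label{eq_t1}\\
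&\|E_j^TW^{-1}E_j\|\leq C_0j/k^2\qquad(j=k,m,d),\label{eq_t2}\\
&\|\Omega e_i\|^2\geq k/(C_0m)\qquad(i=1,\ldots,k),\label{eq_t3}\\
&\|E_m^T(W+(m^2/d)I)^{-1}E_m\|\leq C_0/m.\label{eq_t4}
\end{align}
\end{subequations}
\end{lemma}
\begin{proof}
It suffices to show that each line fails with probability tending to zero as $C_0$ grows. The first two bounds in \eqref{eq_t1} are the usual Gaussian norm and chi-squared estimates \cite{Vershynin}. The third follows from Chebyshev's inequality and the moments \cite{vonRosen}
\[
\E\tr W^{-1}=\frac d{2k},\qquad \operatorname{Var}\tr W^{-1}=\frac{2d(d+2k)}{(2k+1)(2k)^2(2k-2)}.
\]

The Schur complement $(E_j^TW^{-1}E_j)^{-1}$ has law $\mathcal W_j(N')$ with $N'=j+2k+1$ \cite[Section 3.2]{Muirhead}. Its least eigenvalue is below $t^2(\sqrt{N'}-\sqrt{j-1})^2$ with probability at most $(Ct)^{2k+2}+e^{-N'/C}$ \cite{RV}. This gives \eqref{eq_t2}.

For \eqref{eq_t3}, let $V\sim\mathcal W_m(m+2k+1)$ be the Schur complement with $j=m$, partitioned after its first row and column. Then $\|V^{-1}e_1\|\geq(V^{-1})_{11}\|V_{22}^{-1}V_{21}\|$. Here $1/(V^{-1})_{11}\sim\chi^2_{2k+2}$. Given $V_{22}$, the vector $V_{22}^{-1}V_{21}$ is centered Gaussian with covariance $V_{22}^{-1}$, so its squared norm is distributed as $\chi^2_{m-1}/\chi^2_{2k+3}$ \cite[Section 3.2]{Muirhead}. Hence $\|V^{-1}e_1\|^2\geq m/(Ck^3)$ except with probability $3e^{-k/C}$. Symmetry and a union bound give \eqref{eq_t3}.

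For \eqref{eq_t4}, put $R:=(W+(m^2/d)I)^{-1}$, so that $\|R\|\leq d/m^2$. A principal submatrix $W'$ of order $d-m$ has $\E\tr(W')^{-1}=(d-m)/(m+2k)$. By interlacing, $\tr R\leq m\|R\|+\tr(W')^{-1}$, so $\E\tr R\leq2d/m$. By rotational invariance we may replace $E_m$ by $Z(Z^TZ)^{-1/2}$, with $Z\in\R^{d\times m}$ an independent standard Gaussian matrix. Chevet's inequality \cite{Vershynin} gives $\E\|R^{1/2}Z\|\leq C\,\E(\sqrt{\tr R}+\sqrt{m\|R\|})\leq C\sqrt{d/m}$. The least singular value of $Z$ is at least $\sqrt d/4$ except with probability $e^{-d/32}$. Markov's inequality finishes the proof.
\end{proof}

Let $\cT$ be the set of matrices satisfying \eqref{eq_t1}--\eqref{eq_t4}. We now show that a procedure cannot locate a fixed fraction of $\tr W^{-1}$ in $k$ dimensions.

\begin{lemma}\label{lem_core}
For each $\alpha\in(0,1)$ there is $c_1>0$, depending only on $\alpha$, with the following property. Suppose $1/c_1\leq k\leq c_1d$. If a procedure makes $q\leq c_1d^2$ measurements and returns an orthogonal projector $\Pi$ of rank at most $k$, then
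\[
\Pr\left[W\in\cT,\ \ k\tr(\Pi W^{-1})\geq\alpha d\right]\leq e^{-c_1k^2}.
\]
\end{lemma}
\begin{proof}
Condition on the answers, so that $\Gamma:=I-\Pi/2$ is fixed. In Lemma~\ref{lem_dilation}, let $\pi'$ be the Wishart density with $N$ degrees of freedom and scale matrix $\Gamma$. Then $\Sigma=N\Gamma$ and $\mathcal I=\frac N2(\tr\Gamma-d-\log\det\Gamma)\leq Nk$. Take $\tau:=\eta k^2/d^2$ for a small $\eta>0$.

Let $\mathcal L(W)$ be the logarithm of the quantity inside the expectation in \eqref{eq_dilation}, and put $t:=\tau N/(1+\tau)$. For $W\in\cT$ we have $t\|W^{-1}\|\leq C\eta\leq1/2$. Since $\nu=d(d+1)/2$ and $\nu+kd=dN/2$,
\[
\mathcal L(W)=\frac{dN}2\log(1+\tau)-\frac\tau2\tr W+\frac{\tau N}2\tr\Gamma+k\log\det(I-t\Gamma W^{-1}).
\]
The inequality $\log(1-x)\geq-x-x^2$ on $[0,1/2]$ bounds the last logarithm below by $-\tau N\tr(\Gamma W^{-1})-\tau^2N^2\tr W^{-2}$. On $\cT$ we have $\tr W^{-2}\leq\|W^{-1}\|\tr W^{-1}\leq C_0d^2/k^3$. Therefore
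\begin{align*}
\frac{2\mathcal L(W)}{\tau N}&\geq\Big(d-\frac{\tr W}N\Big)+(d-2k\tr W^{-1})+k\tr(\Pi W^{-1})-\frac{\tau d+k}2-2k\tau N\tr W^{-2}\\
&\geq k\tr(\Pi W^{-1})-C(1+d/k+k+\eta d).
\end{align*}
Choose $\eta$, and then $c_1$, so that the last term is at most $\alpha d/2$. On the event in the statement, $\mathcal L(W)\geq\alpha\tau d^2/4$. By Markov's inequality and \eqref{eq_dilation}, this event has conditional probability at most
\[
\exp\left(\tau(2Nk+3q-\alpha d^2/4)\right)\leq\exp(-\alpha\eta k^2/8)\leq e^{-c_1k^2},
\]
provided $c_1$ is small enough.
\end{proof}

The next lemma transfers this hardness from $\R^d$ to the much smaller space $\R^m$. A rough guess of the vectors $u_i$ can be turned, by a cheap polynomial filter, into a projector of the kind just excluded.

\begin{lemma}\label{lem_readout}
There are an absolute integer $A$ and an absolute constant $c_2\in(0,1)$ with the following property. Suppose $m=Ak$ and $1/c_2\leq k\leq c_2d$. If a procedure makes at most $c_2d^2$ measurements and returns $X\in\R^{m\times k}$, then
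\[
\Pr\Big[W\in\cT,\ \ \sum_{i=1}^k\|\Pi_Xu_i\|^2\geq\frac k{128}\Big]\leq e^{-c_2k^2}.
\]
\end{lemma}
\begin{proof}
We may assume that $X$ has orthonormal columns. On $\cT$, \eqref{eq_t3} and \eqref{eq_t2} give
\[
\sum_{i=1}^ku_iu_i^T\preceq\frac{C_0m}k\,\Omega E_kE_k^T\Omega\preceq\frac{C_0m}k\|E_k^T\Omega E_k\|\,\Omega\preceq C_0^2\,\Omega.
\]
So, on the event in the statement, $\tr(X^TE_m^TW^{-1}E_mX)\geq A/(128C_0^2)$.

Let $j:=\lceil d/m\rceil$ and $\gamma:=9d/(2j+1)^2$, so that $m^2/d\leq\gamma\leq3m^2/d$. Define a polynomial $P$ of degree $j$ by
\[
P(9d\sin^2\varphi)=\frac{\sin((2j+1)\varphi)}{(2j+1)\sin\varphi}=\frac1{2j+1}\sum_{l=-j}^j\cos(2l\varphi).
\]
Let $0<\lambda\leq9d$. These two expressions give $P(\lambda)^2\leq\min\{\gamma/\lambda,1\}$. The second, with $1-\cos(2l\varphi)\leq2l^2\sin^2\varphi$, gives $1-P(\lambda)^2\leq\min\{\lambda/\gamma,1\}$. Hence
\[
P(W)^2\preceq2\gamma(W+\gamma I)^{-1},\qquad P(W)^2W^{-1}\succeq W^{-1}-2(W+\gamma I)^{-1}.
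\]
We compute $Y:=P(W)E_mX$ with $jkd\leq2d^2/A$ further measurements. By \eqref{eq_t4}, for large $A$,
\[
\|Y\|^2\leq\frac{6C_0m}d,\qquad \tr(Y^TW^{-1}Y)\geq\frac A{128C_0^2}-\frac{2C_0}A\geq\frac A{256C_0^2}.
\]
Since $\Pi_Y\succeq YY^T/\|Y\|^2$, we get $k\tr(\Pi_YW^{-1})\geq\alpha d$ with $\alpha:=1/(1536C_0^3)$. This $\alpha$ does not depend on $A$. Take $c_1$ from Lemma~\ref{lem_core}, enlarge $A$ so that $A\geq4/c_1$, and take $c_2\leq\min\{c_1/2,1/(4A),1/C_0\}$. Lemma~\ref{lem_core} then applies to $\Pi_Y$.
\end{proof}

\section{Lower Bounds for Limited-Memory Methods}\label{sec_lower}
The hard objective has two parts. The first is a fixed ill-conditioned quadratic with $k$ tasks, each of which amounts to a linear system. The second is a clock that presents these tasks in cyclic order, $\Theta(T)$ times in total. An algorithm with far fewer than $k^2$ bits cannot carry the answers from one cycle to the next, and so pays order $n^2$ evaluations for every cycle. Throughout, $m=Ak$, $\sqrt d\leq k\leq c_2d$, and $d$ is sufficiently large.

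\subsection{Tasks and Gates}
Let $\Theta:=\operatorname{diag}(\sqrt{d/m}\,I_m,I_{d-m})$ and
\[
B:=\frac d{k^2}\,\Theta^{-1}W\Theta^{-1}.
\]
The leading $m\times m$ block of $B^{-1}$ is $\Omega$. On $\cT$, both diagonal blocks of $B^{-1}$ have norm at most $C_0$, so
\begin{equation}\label{eq_B}
\|B^{-1}\|\leq2C_0,\qquad\|B\|\leq9d^2/k^2.
\end{equation}
Fix a smooth nondecreasing function $\chi$ that equals $0$ on $(-\infty,1/4]$ and $1$ on $[1/2,\infty)$. Let $\xi_1,\ldots,\xi_k$ be standard Gaussian vectors in $\R^m$, independent of each other and of $W$. Put
\[
\theta:=\sqrt{\frac{c_2}{2A}},\qquad\delta:=\frac{(C_0A)^{-1/2}}{1+16C_0^2},\qquad g_i:=\xi_i+\theta\sqrt m\,u_i.
\]
For $y\in\R^d$ write $\hat y:=E_m^Ty$. Task $i$ has the \emph{potential} and \emph{gate}
\begin{equation}
U_i(y):=-\arctan(y_i),\qquad G_i(y):=\chi\left(\frac{g_i^T\hat y}{\theta\sqrt m\,\|\hat y\|}\right)\chi\left(\frac{\|\hat y\|}\delta\right),
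\end{equation}
with $G_i(y):=0$ if $\hat y=0$. A query \emph{touches} gate $i$ if $G_i(y)>0$. Once an algorithm touches a gate, it can learn $g_i$ exactly. The noise $\xi_i$ ensures that this reveals little about $W$.

Let $\cG$ be the event that $W\in\cT$ and that $\|\xi_i\|\leq2\sqrt m$ and $|\xi_i^Tu_i|\leq\theta\sqrt m/4$ for all $i$. Then $\Pr[\cG]\geq0.8$.

\begin{lemma}\label{lem_base}
On $\cG$, the functions $U_i$, $G_i$ and their first three derivatives are bounded by an absolute constant. There is an absolute $\epsilon_0\in(0,1]$ such that $\|By+\grad U_i(y)\|\leq\epsilon_0$ implies $G_i(y)=1$.
\end{lemma}
\begin{proof}
The bounds hold because $\|g_i\|\leq3\sqrt m$ and $G_i$ vanishes for $\|\hat y\|\leq\delta/4$. Suppose the gradient condition holds. By \eqref{eq_B}, $\|y\|\leq4C_0$, and $\hat y$ is within $2C_0\epsilon_0$ of $\Omega e_i/(1+y_i^2)$. This vector has norm at least $\delta$ by \eqref{eq_t3}. For small $\epsilon_0$, therefore, $\|\hat y\|\geq\delta/2$ and $\hat y/\|\hat y\|$ is within $\theta/12$ of $u_i$. Since $g_i^Tu_i\geq\frac34\theta\sqrt m$, both arguments of $\chi$ are at least $1/2$.
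\end{proof}

\begin{lemma}\label{lem_window}
Let $\Phi$ be a smooth function that does not depend on $W$ or on the $\xi_i$, and let
\[
f(y,z)=\tfrac12y^TBy+\Phi(y,z,G_1(y),\ldots,G_k(y)).
\]
Consider a deterministic algorithm with unlimited memory that makes $q\leq c_2d^2$ evaluations of $f$, or $q\leq c_2d$ calls to a gradient oracle. The probability that $W\in\cT$ and all $k$ gates are touched is at most $e^{-c_3k^2}$, for an absolute $c_3>0$.
\end{lemma}
\begin{proof}
Let $t_i$ be the first time gate $i$ is touched, and let $a_i:=\hat y/\|\hat y\|$ at that query. Then $g_i^Ta_i>\theta\sqrt m/4$. Hence one of the following holds for at least $k/2$ indices $i$:
\[
\text{(a)}\quad\xi_i^Ta_i>\theta\sqrt m/8,\qquad\qquad\text{(b)}\quad u_i^Ta_i>1/8.
\]

For (a), condition on $W$ and fix one of the $q^k$ possible lists $(t_1,\ldots,t_k)$. Consider the modified run in which $G_i$ is replaced by zero in all answers before time $t_i$. If the list is correct, this is the true run, since $G_i\geq0$ has zero gradient wherever it vanishes. In the modified run, $a_i$ depends only on those $\xi_j$ with $t_j<t_i$; we set $a_i:=e_1$ if $\hat y=0$. Exposing the $\xi_i$ in order of $t_i$, with ties broken by index, shows that the $\xi_i^Ta_i$ are independent standard Gaussians. So case (a) has probability at most
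\[
(2q)^k\exp(-\theta^2mk/256)=(2q)^k\exp(-c_2k^2/512).
\]

In case (b), the vectors $\hat y$ at some $k$ query times form a matrix $X$ with $\sum_i\|\Pi_Xu_i\|^2\geq k/128$. Let $\mathcal E$ be the event that such times exist and $W\in\cT$. Let $\Pr_0$ be the law under which the $g_i$ are independent standard Gaussian vectors, independent of $W$. Under $\Pr_0$ and given the $g_i$, every answer can be computed from $y^TBy$, or from $By$ for a gradient oracle. So Lemma~\ref{lem_readout} gives $\Pr_0[\mathcal E]\leq q^ke^{-c_2k^2}$. Given $W$, the true law shifts each $g_i$ by a vector of squared norm $\theta^2m$. Hence $\E_0(d\Pr/d\Pr_0)^2=e^{\theta^2mk}=e^{c_2k^2/2}$, and the Cauchy--Schwarz inequality gives $\Pr[\mathcal E]\leq q^{k/2}e^{-c_2k^2/4}$.

Finally, $k\log(2q)=o(k^2)$ because $k\geq\sqrt d$.
\end{proof}

\subsection{Presenting the Tasks in Order}
A chain with one direction per stage, as in \cite{Carmon20}, has at most $n$ stages. To allow any polynomial number, we nest short chains at increasing length scales.

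Take a tree in which every internal node has $b$ ordered children, with $b$ even. The leaves are at level $0$ and the root is at level $h$. A leaf is \emph{required} if the path to it always takes one of the first $b/2$ children. We assign the tasks $1,\ldots,k,1,\ldots,k,\ldots$ to the $(b/2)^h$ required leaves from left to right, and task $1$ to the others. A leaf $v$ inherits the potential $U_v$ and the gate $G_v$ of its task.

The variables are $y$ and blocks $z^j_s\in\R^\ell$, for $0\leq j<h$ and $1\leq s\leq b$. Each node $v$ other than the root has an independent \emph{key} $w_v$, uniform in the unit ball of $\R^\ell$. If $v$ is at level $j$ and is the $s$th child of its parent, put
\[
R_j:=b^{j/2},\qquad r_v:=\|z^j_s/R_j-w_v\|.
\]
Fix smooth nondecreasing functions $\psi,\phi,\zeta$ on $[0,\infty)$ that vanish near $0$ and satisfy:
\begin{itemize}
\item $\psi'\geq1$ on $[1/8,1/4]$, and $\psi$ is constant on $[1/2,\infty)$;
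\item $\phi'\geq1$ on $[1/4,4]$, and $\phi$ is constant on $[5,\infty)$;
\item $\zeta=0$ on $[0,2]$, and $\zeta'=1$ on $[3,\infty)$.
\end{itemize}
For a node $v$ at level $j+1$ with children $v_1,\ldots,v_b$, define
\begin{subequations}
\begin{align}
p_s&:=\chi(2r_{v_s}),\qquad\alpha_s:=p_s\prod_{t<s}(1-p_t),\\
U_v&:=\sum_{s=1}^b\alpha_s\Big(U_{v_s}+\eta_jR_j\,G_{v_s}\phi(r_{v_s})\Big)+\Lambda_jR_j^2\sum_{s=1}^b\psi(r_{v_s}),\label{eq_U}\\
G_v&:=1-\chi\bigg(2\Big(\frac1b\sum_{s=1}^br_{v_s}^2\Big)^{1/2}\bigg).
\end{align}
\end{subequations}
The constants $\eta_j\in(0,1/2]$ and $\Lambda_j>0$ are chosen in Lemma~\ref{lem_clock}. The weights $\alpha_s$ select the first child whose key has not been reached. The term containing $\phi$ points to that key, but only where the gate of the child is positive. Lastly, let
\[
Q_j:=\tfrac12y^TBy+\sum_{i<j}\sum_{s=1}^bR_i\,\zeta(\|z^i_s\|/R_i).
\]

\begin{lemma}\label{lem_weights}
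For every unit direction $u$ and $0\leq l\leq3$, we have $\sum_s|\partial_u^l\alpha_s|\leq CR_j^{-l}$, where $C$ is independent of $b$ and $\ell$.
\end{lemma}
\begin{proof}
By scaling, take $R_j=1$. It suffices to bound $\partial_u^l\Psi$ for $\Psi:=\sum_s\pm\alpha_s$ with arbitrary signs. As a function of $p$, $\Psi$ is the expected sign at the first success among independent trials with success probabilities $p_s$, counted as zero if all fail. It is affine in each $p_s$, and $|\Psi|\leq1$. For a nonempty index set $J$,
\[
\Big|\frac{\partial^{|J|}\Psi}{\partial p_J}\Big|\leq2^{|J|}P_J,\qquad P_J:=\prod_{t<\max J,\ t\notin J}(1-p_t),
\]
because trial $\max J$ is irrelevant after an earlier success. Also $\sum_{|J|=l}P_J\prod_{s\in J}p_s\leq1$, since each term is the probability that the first $l$ successes occur at $J$.

Let $u_s$ be the block of $u$ that corresponds to $z^j_s$. Then $|\partial_u^lp_s|\leq C\|u_s\|^l$. A nonnegative function with bounded Hessian has gradient at most a constant times its square root, so also $|\partial_up_s|\leq C\sqrt{p_s}\|u_s\|$. Now apply the chain rule. The terms with only first derivatives of the $p_s$ sum to at most $C\sum_{|J|=l}P_J\prod_{s\in J}\sqrt{p_s}\|u_s\|\leq C$, by Cauchy--Schwarz. The terms with a single factor $\partial_u^2p_s$ or $\partial_u^3p_s$ sum to at most $C\sum_s\|u_s\|^2\leq C$. The remaining terms contain $\partial_u^2p_s\,\partial_up_t$ with $t\neq s$. For fixed $s$, the first argument with trial $s$ removed bounds their sum by $C\|u_s\|^2$.
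\end{proof}

\begin{lemma}\label{lem_clock}
There are positive constants $\eta_j,\Lambda_j,M_j,\epsilon_j$, depending only on $j$, such that on $\cG$ every node $v$ at level $j$ satisfies:
\begin{enumerate}
\item[(i)] $\|\grad^lU_v\|\leq M_jR_j^{\max\{2-l,0\}}$ and $\|\grad^lG_v\|\leq M_jR_j^{-l}$ for $0\leq l\leq3$;
\item[(ii)] $G_v=1$ at every point where $\|\grad(Q_j+U_v)\|\leq\epsilon_j$.
\end{enumerate}
\end{lemma}
\begin{proof}
Level $0$ is Lemma~\ref{lem_base}. Let $v$ be at level $j+1$, and allow $C$ to depend on $j$. By Lemma~\ref{lem_weights} and the product rule, the $l$th derivative of the first sum in \eqref{eq_U} has norm at most $CR_j^{\max\{2-l,0\}}$, whatever the values of $\eta_j\leq1/2$ and $\Lambda_j$. The second term in \eqref{eq_U} is separable over blocks. Its derivatives of orders $0,1,2,3$ are bounded by $C\Lambda_j$ times $bR_j^2$, $\sqrt bR_j$, $1$ and $R_j^{-1}$, respectively. The gate $G_v$ is a fixed radial function at length scale $\sqrt bR_j=R_{j+1}$. This proves (i).

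For (ii), choose $\eta_j$ with $\eta_jM_j\max\phi\leq\epsilon_j/2$, and put $\epsilon_{j+1}:=\min\{\epsilon_j,\eta_j\}/2$. Take a point with $\|\grad(Q_{j+1}+U_v)\|\leq\epsilon_{j+1}$. Let $\partial_s$ be the derivative in the block $z^j_s$ along the unit vector pointing away from $R_jw_{v_s}$. Where $\|z^j_s\|\geq2R_j$, this vector makes an angle of at most $\pi/6$ with $z^j_s$. Hence $\partial_sQ_{j+1}\geq0$, and $\partial_sQ_{j+1}\geq1/2$ if $r_{v_s}\geq4$.

If $r_{v_s}\in[1/8,1/4]$, then $\partial_s(Q_{j+1}+U_v)\geq(\Lambda_j-C)R_j\geq1$ for a large enough $\Lambda_j$. So this happens for no $s$, and the weights are locally constant.

Suppose that some $r_{v_s}>1/4$, and take the first such $s$. Then $\alpha_s=1$ and the other weights vanish. The gradient with respect to $y,z^0,\ldots,z^{j-1}$ equals
\[
\grad(Q_j+U_{v_s})+\eta_jR_j\phi(r_{v_s})\grad G_{v_s},
\]
and its second term has norm at most $\epsilon_j/2$. By induction, $G_{v_s}=1$. But then $\partial_s(Q_{j+1}+U_v)\geq\eta_j\phi'(r_{v_s})+\partial_sQ_{j+1}\geq\eta_j$, a contradiction. So all $r_{v_s}<1/8$, and $G_v=1$.
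\end{proof}

The hard objective, before rescaling, is
\begin{equation}\label{eq_hard}
f:=Q_h+U_{\textnormal{root}}+M_hb^h.
\end{equation}

\begin{lemma}\label{lem_order}
Fix $W$, the $\xi_i$, and a deterministic algorithm that makes $K$ queries to either oracle for \eqref{eq_hard}. With probability at least $1-2b^hK2^{-\ell}$ over the keys, the following holds. If some query has $G_{\textnormal{root}}>0$, then the gates of the required leaves, taken from left to right, are touched at a strictly increasing sequence of times.
\end{lemma}
\begin{proof}
Let $\mu_v$ be the product of the weights $\alpha_s$ along the path from the root to $v$, with $\mu_{\textnormal{root}}:=1$. A query \emph{opens} $v$ if $\mu_vG_v>0$, and \emph{hits} $v$ if $r_v<1/2$. Let $t_v\leq\infty$ be the first time $v$ is opened.

Let $v$ have parent $v'$. On expanding \eqref{eq_U}, we see that $w_v$ enters $f$ only through $\chi(2r_v)$, $\psi(r_v)$, and the multiples of $\mu_vG_v\phi(r_v)$ and $\mu_{v'}G_{v'}\phi(r_{v'})$. The last is absent if $v'$ is the root. Replace the first two by their values at $r_v=1/2$, and delete the other two. The resulting function does not depend on $w_v$. It has the same value and gradient as $f$ at every point that does not hit $v$ and opens neither $v$ nor $v'$. Each query of the run on this function hits $v$ with probability at most $2^{-\ell}$, by comparing volumes. There are fewer than $2b^h$ nodes. So, with the stated probability,
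\begin{equation}\label{eq_nohit}
\text{every hit of every $v$ occurs strictly after }\min\{t_v,t_{v'}\}.
\end{equation}

Assume \eqref{eq_nohit}, and let $v$ be an internal node with $t_v<\infty$. At time $t_v$ we have $\sum_sr_{v_s}^2<b/16$, so more than $3b/4$ children are hit. Hence $t_{v_s}<t_v$ for some $s>b/2$. Any query that opens $v_i$ or one of its descendants has $\alpha_i>0$, and so hits $v_{i-1}$ if $i\geq2$. If that query precedes $t_v$, then it comes strictly after $t_{v_{i-1}}$. It follows that $t_{v_1}<\cdots<t_{v_s}<t_v$, and that for $2\leq i\leq s$ no descendant of $v_i$ is opened by time $t_{v_{i-1}}$. Applying this from the root downwards shows that the required leaves are opened in order, at distinct times.
\end{proof}

\subsection{Worst-Case Complexity}
We can now prove the main result.

\begin{theorem}\label{thm_lower}
For every $D\geq1$ there is a constant $C_D$ with the following property. Suppose
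\[
n\geq C_D,\qquad\kappa\geq C_D,\qquad n\leq T\leq n^D,\qquad n\leq S\leq n^2/C_D.
\]
If an $S$-bit algorithm with $K$ evaluations returns an $\epsilon$-critical point with probability at least $1/2$ for every $f$ satisfying Assumption~\ref{ass_f}, then
\begin{equation}\label{eq_lower}
K\geq\frac{nT}{C_D}\min\left\{\sqrt\kappa,\ \frac n{\sqrt S}\right\}.
\end{equation}
With a gradient oracle, the same holds with the right-hand side divided by $n$. Both bounds remain true if success is only required for infinitely differentiable $f$ with $\kvar\leq C_D$.
\end{theorem}
\begin{proof}
Constants in this proof depend only on $D$. We may assume $K<n^{D+2}$, and we count the output as a final query. Set $d:=\lfloor n/2\rfloor$, $h:=\lceil3D\rceil$ and $\ell:=\lceil\sqrt n\rceil$. For a large constant $C'$, let
\[
k:=\left\lceil C'\max\{\sqrt S,\ n/\sqrt\kappa\}\right\rceil,
\]
and let $b$ be the largest even integer with $C'b^h\leq T$. Then $b\leq n^{1/3}$. If $C_D$ is large enough, we have $\sqrt d\leq k\leq c_2d$, $(b/2)^h\geq T/C\geq k$ and $d+hb\ell\leq n$. So \eqref{eq_hard} defines a smooth function on $\R^n$, constant in any unused coordinates.

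On $\cG$, Lemma~\ref{lem_clock} gives $f\geq0$ and $f(0)\leq2M_hb^h$. It also bounds the second and third derivatives of $f-\frac12y^TBy$ by a constant $M$. Put
\[
\bar f(x):=\frac{\epsilon\varrho}{\epsilon_h}f(x/\varrho),\qquad\varrho:=\sqrt{\frac{M\epsilon}{\epsilon_hL_H}}.
\]
The Hessian of $\bar f$ is $L_H$-Lipschitz, and its $\kvar$ is bounded by a constant. By \eqref{eq_B},
\[
\|\grad^2\bar f\|\leq C\sqrt{L_H\epsilon}\,n^2/k^2,\qquad\bar f(0)\leq C\epsilon^{3/2}L_H^{-1/2}b^h,
\]
with $C$ independent of $C'$. So $\bar f$ satisfies Assumption~\ref{ass_f} if $C'$ is large. Its $\epsilon$-critical points correspond to the $\epsilon_h$-critical points of $f$, and we may regard the algorithm as running on $f$. With probability at least $0.4$, the event $\cG$ holds and the algorithm succeeds. In that case $G_{\textnormal{root}}=1$ at the output, by Lemma~\ref{lem_clock}(ii).

Let $q:=\lfloor c_2d^2\rfloor$, or $q:=\lfloor c_2d\rfloor$ for a gradient oracle. Condition on the seed and the keys. Each starting time and each state in $\{0,1\}^S$ define a deterministic algorithm for the next $q$ queries, and Lemma~\ref{lem_window} applies to each of these. So the probability that $W\in\cT$ and some $q$ consecutive queries touch all $k$ gates is at most
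\[
(K+1)\,2^Se^{-c_3k^2}\leq0.1,
\]
if $C'$ is large. The exceptional event of Lemma~\ref{lem_order} also has probability at most $0.1$.

Hence there is a successful run in which neither exception occurs. By Lemma~\ref{lem_order}, this run contains $\lfloor(b/2)^h/k\rfloor\geq T/(Ck)$ disjoint time intervals, in each of which all $k$ gates are touched. Each interval has more than $q$ queries. Therefore $K\geq qT/(Ck)$, which is the claimed bound for each oracle.
\end{proof}

\section{Upper Bounds in the Same Model}\label{sec_upper}
The rates in this section are essentially those of \cite{Agarwal,Carmon18,ZhangGu} and \cite{Adil}. We include a short proof because a comparison with Theorem~\ref{thm_lower} needs them for function values and finitely many bits.

Assume $1\leq\kappa,T\leq n^D$, and let all constants depend on $D$. Replace $f(x)$ by $L_H^2\lambda^{-3}f(\lambda x/L_H)$, where $\lambda:=\sqrt{L_H\epsilon}/6$. Then the Hessian is $1$-Lipschitz with norm at most $6\kappa$, and $f(0)\leq216T$. It suffices to find $x$ with $\|\grad f(x)\|\leq6$ and $\grad^2f(x)\succeq-6I$.

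Within distance $n^{O(1)}$ of the origin, $f$ and $\grad f$ have size $n^{O(1)}$. Finite differences of width $n^{-O(1)}$ therefore give a gradient or a Hessian--vector product to any prescribed inverse polynomial accuracy, using $O(n)$ evaluations and $O(\log n)$ bits per entry. The following is the standard Chebyshev acceleration of matrix powers \cite{Sachdeva}.

\begin{lemma}\label{lem_power}
Let $J$ be symmetric with $\|J\|\leq1$, and let $r,\|v\|\leq n^{O(1)}$. Then $J^rv$ and $\sum_{i<r}J^iv$ can be computed to any prescribed inverse polynomial accuracy from $O(\sqrt{r\log n})$ products with $J$ of inverse polynomial accuracy, using $O(n\log n)$ bits.
\end{lemma}
\begin{proof}
Let $\mathsf T_l$ be the Chebyshev polynomials, and let $Y_i$ be a sum of $i$ independent random signs. Then $x^i=\E\,\mathsf T_{|Y_i|}(x)$. For $i\leq r$, dropping the degrees above $l$ changes this by at most $2e^{-l^2/(2r)}$ on $[-1,1]$. The three-term recurrence for $\mathsf T_l(J)v$ stores $O(1)$ vectors. An error in it propagates through Chebyshev polynomials of the second kind, and so grows by a factor of at most $l+1$.
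\end{proof}

Algorithm~\ref{alg} uses a symmetric reference matrix $\bar H$, and we write $|\bar H|:=(\bar H^2)^{1/2}$. A vector whose computation overflows is set to zero.

\begin{algorithm}[tbh]
\begin{algorithmic}[1]
\Statex \textbf{Inputs:} $x=0$, a large constant $C$, and a rule giving $\bar H$ and $\rho\geq1$ with $\|\grad^2f(x)-\bar H\|\leq\rho$.
\Loop
\State Write $g=\grad f(x)$, $H=\grad^2f(x)$, $M=5(|\bar H|+\rho I)$ and $B_\nu=M^{-1/2}(H+\nu I)M^{-1/2}$.
\State Draw a uniform unit vector $\xi$. For each power of two $\beta\in[1/(35\rho),1]$, compute
\[
v_\beta\approx M^{-1/2}\Big(\frac{I-B_2}{1+\beta}\Big)^{\lceil C\beta^{-1}\log n\rceil}\xi.
\]
\State Compute $s\approx-M^{-1/2}\sum_{i<C\rho\log n}(I-B_4)^iM^{-1/2}g$.
\State Evaluate $f$ at $x+s/\max\{1,\|s\|\}$, and at $x\pm v_\beta/\|v_\beta\|$ for each $v_\beta\neq0$.
\State If one of these points lowers $f$ by $1/2$, move to it. Otherwise \Return $x+s$.
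\EndLoop
\end{algorithmic}
\caption{Finite-difference method with second-order convergence.}
\label{alg}
\end{algorithm}

\begin{theorem}\label{thm_upper}
Suppose Assumption~\ref{ass_f} holds and $1\leq\kappa,T\leq n^D$. A second-order $\epsilon$-critical point can be found with probability at least $0.9$ using any of the following:
\begin{enumerate}
\item[(i)] $O(n\log n)$ bits and $O(n\sqrt\kappa\,T\log n)$ evaluations;
\item[(ii)] $O(n^2\log n)$ bits and $O(n^2+n^{4/3}T\log n)$ evaluations;
\item[(iii)] $O(n^2\log n)$ bits and $O(n^2+nT\log n)$ evaluations, if $\kvar$ is at most a known constant.
\end{enumerate}
With a gradient oracle, the evaluation counts are divided by $n$.
\end{theorem}
\begin{proof}
We have $\|B_2\|,\|B_4\|\leq1$. Let $\sigma:=\max\{3,-\lambda_{\min}(H)\}$. Then $|\bar H|\preceq\bar H+2(\sigma+\rho)I$, so
\begin{equation}\label{eq_M}
M\preceq5\big(H+(2\sigma+4\rho)I\big).
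\end{equation}

Suppose $\sigma>3$. Testing \eqref{eq_M} on a leftmost eigenvector of $H$ gives $\lambda_{\min}(B_2)\leq-1/(35\rho)$. So some $\beta$ in the list has $\beta/2\leq-\lambda_{\min}(B_2)\leq\beta$, and Lemma~\ref{lem_power} applies to it. Except with probability $1/(5000T)$, the squared component of $\xi$ along a leftmost eigenvector of $B_2$ is at least $n^{-a}$, for a constant $a$. With $r:=\lceil C\beta^{-1}\log n\rceil$ and $C$ large, the exact vector $v_\beta$ then satisfies
\[
v_\beta^T(H+2I)v_\beta\leq(1+\beta)^{-2r}\Big(1-\frac\beta2n^{-a}(1+\beta/2)^{2r}\Big)\leq-n^{-O(1)}.
\]
The computed vector therefore has $v_\beta^THv_\beta<-2\|v_\beta\|^2$. The Taylor error of a unit step is at most $1/6$, so one of the two signs lowers $f$ by at least $5/6$.

Suppose $\sigma=3$. Then \eqref{eq_M} gives $B_4\succeq I/(35\rho)$, so the computed $s$ has $\|(H+4I)s+g\|\leq1$. If $\|s\|>1$, then $u:=s/\|s\|$ satisfies
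\[
g^Tu+\tfrac12u^THu\leq1-(\|s\|-\tfrac12)\,u^T(H+4I)u-2\leq-1,
\]
and again $f$ falls by at least $5/6$. If $\|s\|\leq1$, then $\|\grad f(x+s)\|\leq5.5$ and $\grad^2f(x+s)\succeq-4I$. These inequalities leave room to round trial points and values to $O(\log n)$ bits per entry.

There are at most $432T+1$ iterations, so the output is correct with probability at least $0.9$. Each iteration uses $O(\sqrt\rho\log n)$ products. For (i), take $\bar H=0$ and $\rho=6\kappa$. For (ii), recompute $\bar H$ by finite differences every $\lceil n^{2/3}\rceil$ iterations, at a cost of $O(n^2)$ evaluations, so that $\rho=O(n^{2/3})$. For (iii), compute it once, so that $\rho=O(1)$.
\end{proof}

\paragraph*{Summary of complexity}
In the range of Theorem~\ref{thm_lower}, suppose $Cn\log n\leq S\leq n^2/\kappa$. Then the optimal number of evaluations is $n\sqrt\kappa\,T$ up to a factor $O(\log n)$, for both notions of criticality. Extra memory in this range gives no polynomial gain, whereas a stored Hessian does once $\kappa$ is polynomially larger than $n^{2/3}$.

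Table~\ref{tab} shows the case $\kappa=n$, which includes $F=L_g=L_H=1$ and $\epsilon=n^{-2}$. By \eqref{eq_lower}, the rate $\tilde O(n^{4/3}T)$ requires $S=\tilde\Omega(n^{4/3})$. For $\kvar\leq C_D$, the rate $\tilde O(nT)$ requires $S=\tilde\Omega(n^2)$.

\begin{table}[tbh]
\centering
\begin{tabular}{cccc}
\hline
Memory (bits) & Lower bound & Upper bound & Upper bound, $\kvar\leq C_D$\\ \hline
$O(n\log n)$ & $\tilde\Omega(n^{3/2}T)$ & $\tilde O(n^{3/2}T)$ & $\tilde O(n^{3/2}T)$\\
$O(np\log n)$ & $\tilde\Omega(n^{3/2}p^{-1/2}T)$ & $\tilde O(n^{3/2}T)$ & $\tilde O(n^{3/2}T)$\\
$O(n^2\log n)$ & -- & $\tilde O(n^{4/3}T)$ & $\tilde O(nT)$\\ \hline
\end{tabular}
\caption{Evaluation complexity for $\kappa=n$, $n\leq T\leq n^D$ and $p\ll n/\log n$. The lower bounds also hold for $\kvar\leq C_D$.}
\label{tab}
\end{table}

\begin{remark}
With $2p+1$ interpolation points, the method RSDFO-Q of \cite{CR24} stores $O(np)$ numbers. So does a quasi-Newton method with $p$ stored pairs and finite-difference gradients. With words of polylogarithmic length, the second row of Table~\ref{tab} applies to both. No rule for choosing subspaces or reusing points can make them match the full-space bound unless $p=\tilde\Omega(n^{1/3})$.
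\end{remark}

\section{Conclusion}
Small memory and full-space evaluation efficiency cannot both be guaranteed in smooth nonconvex optimization. Up to $n^2/\kappa$ bits, an accelerated finite-difference method is optimal within a logarithmic factor. On ill-conditioned problems, a stored quadratic model is faster by a polynomial factor.

Our bounds do not determine the complexity when $n^2/\kappa\ll S\ll n^2$. In particular, the memory needed for $\tilde O(n^{4/3}T)$ evaluations is only located between $\tilde\Omega(n^{4/3})$ and $\tilde O(n^2)$ bits. We have also assumed that $T$ is polynomial in $n$, and the constants are far from practical. The hard Hessians have order $n$ large eigenvalues, so the results leave room for the advantages of subspace methods on problems of low effective rank.

\end{document}
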